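\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\usepackage[margin=1.20in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Sym}{\mathcal{S}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}

\title[Discretely self-similar blow-up for large powers]{Discretely self-similar blow-up for the real-valued\\ defocusing NLW with large powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

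\begin{document}

\begin{abstract}
For every sufficiently large odd $p$ and every $d\ge6$, we construct a nonzero real-valued solution of $\partial_t^2u-\Delta u+u^p=0$ in a backward light cone which is exactly discretely self-similar and real-analytic across the cone. Cadiot, Ionescu and Palasek obtained such solutions for $p=3,5,7$ with computer assistance. Our proof uses no numerical computation, and it identifies the solution as $p\to\infty$: the scaling ratio is asymptotic to $p$, and over one half-period the solution converges to an explicit free wave.

The profile is not radial. The nonlinearity acts only near two three-dimensional submanifolds of the light cone, where it creates a weak wave of frequency $p$. This wave focuses into a copy of the original one which is $p$ times smaller and has the opposite sign.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem}
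Let $p\ge3$ be odd. We study real-valued solutions of
\begin{equation}\label{eq:nlw}
\Box u+u^p=0,\qquad \Box:=\partial_t^2-\Delta,\qquad x\in\R^d .
\end{equation}
Put $\alpha:=\frac2{p-1}$. The rescaling $u\mapsto\kappa^\alpha u(\kappa t,\kappa x)$ maps solutions to solutions, and the critical Sobolev exponent is $s_c:=\frac d2-\alpha$. For $s_c\le1$ there is a well-developed global regularity theory; see \cite{St,Gr,SS} for the critical case. For $s_c>1$, global existence is known in many cases under an a priori bound on the critical norm \cite{KM,KV}.

The first smooth blow-up solutions in the supercritical range concerned other equations. Tao \cite{Ta} treated wave systems with a specially chosen potential. Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS} treated the defocusing Schr\"odinger equation, starting from imploding solutions of the Euler equations. Shao--Wei--Zhang \cite{SWZ1} and Buckmaster--Chen \cite{BC} used relativistic implosions for the complex-valued wave equation.

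Two mechanisms are now available for the real equation \eqref{eq:nlw}. Cadiot--Ionescu--Palasek \cite{CIP} constructed radial \emph{discretely self-similar} (DSS) solutions, with analytic profiles, for $(d,p)=(9,3)$, $(7,5)$ and $(6,7)$. These grow at the self-similar (type I) rate $(T-t)^{-\alpha}$. Their proof validates a numerical approximation, one pair $(d,p)$ at a time. Shao--Wei--Zhang \cite{SWZ2} then proved blow-up for $d\ge4$ and all large odd $p$ by the implosion mechanism. Their solutions grow like $(T-t)^{-\alpha\beta}$ with $\beta>1$, so they are not invariant under any rescaling.

Here we show that exact DSS blow-up occurs for all but finitely many odd powers in each dimension $d\ge6$, which is the lowest dimension reached in \cite{CIP}.

\subsection{The main theorem}
Identify $\R^6$ with $\C^3$, and write $x\cdot e$ for the real scalar product. The group $G:=U(1)\times SO(3)$ has two three-dimensional orbits in $\Sp^5$,
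\[
M_+:=\{e^{i\vartheta}n:\ \vartheta\in\R,\ n\in\Sp^2\},\qquad M_-:=\Big\{\frac{n+in'}{\sqrt2}:\ n,n'\in\Sp^2,\ n\perp n'\Big\}.
\]
Let $\mu_\pm$ be their invariant probability measures, and define the free wave
\begin{equation}\label{eq:U}
U(t,x):=\frac{e^t\,\Phi(x)}{h_0},\qquad\Phi(x):=\int e^{x\cdot e}\,d(\mu_+-\mu_-)(e),\qquad h_0:=\max_{x\in\R^6}e^{-|x|}|\Phi(x)| .
\end{equation}

\begin{theorem}\label{thm:main}
There is $p_0$ such that the following holds for every odd $p\ge p_0$.

(i) There are $\omega>0$, $\rho_*>1$ and a nonzero real-analytic function $W:\R\times\{y\in\R^6:|y|<\rho_*\}\to\R$, with $W(\theta+\pi,y)=-W(\theta,y)$, such that for every $T>0$
\begin{equation}\label{eq:ustar}
u^*(t,x):=(T-t)^{-\alpha}\,W\Big(\omega\log\frac1{T-t},\,\frac x{T-t}\Big)
\end{equation}
solves \eqref{eq:nlw} in $\{|x|<\rho_*(T-t)\}\subset\R^{1+6}$.

(ii) Let $\kappa:=e^{\pi/\omega}$. As $p\to\infty$ we have $\kappa/p\to1$, $\max_{|y|\le1}|W|\to1$, and
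\[
\sup\big\{|u^*(T+t,x)-U(t,x)|:\ |x|\le-t,\ \kappa^{-1/2}\le-t\le\kappa^{1/2}\big\}\to0 .
\]

(iii) Let $d\ge6$ and $T>0$, and write $x=(x',x'')\in\R^6\times\R^{d-6}$. Then $u^*(t,x')$ is a DSS solution in the cone $\{|x|\le T-t\}\subset\R^{1+d}$, and
\[
0<\limsup_{t\uparrow T}\,(T-t)^\alpha\sup_{|x|\le T-t}|u^*(t,x')|<\infty .
\]
There are real data in $C_c^\infty(\R^d)\times C_c^\infty(\R^d)$ whose maximal smooth solution $u$ has lifespan $T'\le T$, equals $u^*(t,x')$ in this cone for $t<T'$, and satisfies $\limsup_{t\uparrow T'}\|u(t)\|_{L^\infty}=\infty$.
\end{theorem}

\begin{remark}
\begin{enumerate}[(i)]
\item \emph{What is new.} Finite-time blow-up for large $p$ already follows from \cite{SWZ2}. The new assertions are the exact self-similarity, the type I rate, the analytic profile and its asymptotics. They extend the existence of DSS profiles in \cite{CIP} from three powers to all large ones, without a computer. The mechanism does not involve the Euler equations.

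\item \emph{Symmetry.} The profile is $G$-invariant and vanishes at $y=0$. A radial free wave is an average of its values on the axis $x=0$, so it cannot have a strict maximum on the light cone. Since our argument needs such a maximum, it cannot be carried out radially.

\item \emph{Profiles independent of $\theta$.} These do not exist when $s_c\le\frac32$; see \cite[Proposition~2.2]{Ta} and \cite[Section~2]{CIP}. In Appendix~\ref{app} we extend this to $s_c\le\frac52$, which covers every power when $d\le5$.

\item \emph{Limitations and open questions.} One would like to have DSS profiles for all $s_c>1$, and we do not prove this. The threshold $p_0$ is not explicit, and the theorem says nothing about $d\le5$. As in \cite{SWZ2} and \cite[Theorem~1.1(iii)]{CIP}, we cannot exclude an earlier singularity outside the cone, so we obtain $T'\le T$ rather than $T'=T$. We do not address stability.
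\end{enumerate}
\end{remark}

\subsection{Strategy of the proof and the main ideas}
Place the vertex of the cone at the origin.

\subsubsection{Contact and focusing.} When $p$ is large, $u^p$ is negligible except where $|u|$ is close to $1$. In the cone, $|U|$ reaches the value $1$ only on the lateral boundary, at one radius $R_0$, in the directions $M_\pm$. We call this the contact set. Because $U^p=e^{pt}(\Phi/h_0)^p$, the nonlinearity emits from the contact set a wave with time dependence $e^{pt}$. Near the vertex, this wave is a superposition of the plane waves $e^{p(t+x\cdot e)}$, $e\in M_\pm$. It is therefore a negative multiple of $U(pt,px)$, and the process can start again at the scale $1/p$.

\subsubsection{Why dimension six.} The emitted wave can be treated perturbatively only if its size at the contact set is much less than $1/p$. Focusing from a manifold of dimension $j$ multiplies its size by $p^{j/2}$. To get back to size $1$ we thus need $j\ge3$, for contacts of both signs. We obtain this from Cartan's isoparametric quartic on $\Sp^5$ \cite{Ca}, whose focal manifolds are $M_\pm$. No isometry is needed to exchange $M_+$ and $M_-$: the Laplacian on $G$-invariant functions reduces to the Legendre operator, which has a reflection symmetry of its own.

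Isoparametric reductions are a known tool for elliptic equations \cite{HP,FP}. Large powers were used in different ways in \cite{OAI} and \cite{SWZ2}. The role of linear focusing for rough solutions of \eqref{eq:nlw} is discussed in \cite[Appendix~A]{CIP}.

\subsubsection{The fixed point.} We write $u$ as a sum of rescaled copies of one wave $v$, and solve for $v$ and $\kappa$ by Schauder's theorem. The size of $u^p$ is very sensitive to the maximum of $u$. We remove this difficulty by allowing an arbitrary positive constant in front of $u^p$, which is scaled away at the end.

\subsection{Organization}
Section~\ref{sec:red} reduces the theorem to Proposition~\ref{prop:main}. Section~\ref{sec:U} describes the symmetry class and the wave $U$. Section~\ref{sec:fp} sets up the fixed-point problem, and Section~\ref{sec:bounds} contains the estimates and the proof of Proposition~\ref{prop:main}. Appendix~\ref{app} is independent of the rest.

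\section{Self-similarity and the reduction to profiles}\label{sec:red}

Until the appendix we work in dimension $6$, except in the proof of Theorem~\ref{thm:main}(iii). We write $X=(t,x)$ and
\[
\K:=\{X:|x|\le-t\},\qquad\K(a,b):=\{X\in\K:a\le-t\le b\}.
\]

\begin{proposition}\label{prop:main}
For every large odd $p$ there are $\kappa>1$ and a real solution $u\in C^\infty(\K\setminus\{0\})$ of \eqref{eq:nlw} such that
\begin{equation}\label{eq:dss}
\kappa^\alpha u(\kappa X)=-u(X).
\end{equation}
As $p\to\infty$, $\kappa/p\to1$ and $\sup_{\K(\kappa^{-1/2},\kappa^{1/2})}|u-U|\to0$.
\end{proposition}

\subsection{Analyticity}
\begin{lemma}\label{lem:analytic}
A solution $u\in C^\infty(\K\setminus\{0\})$ of \eqref{eq:nlw} satisfying \eqref{eq:dss} extends to a real-analytic solution in $\{t<0,\ |x|<\rho_*|t|\}$ for some $\rho_*>1$.
\end{lemma}

\begin{proof}
Let $[z]_a:=\sup_{t<0}|t|^a\|z(t,|t|\cdot)\|_{H^4(B_1)}$, where $B_r\subset\R^6$ is the ball of radius $r$. Since $H^4(B_1)$ is an algebra, $[z_1z_2]_{a_1+a_2}\le C[z_1]_{a_1}[z_2]_{a_2}$. By \eqref{eq:dss}, the quantities
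\[
A_j:=\max_{|\beta|=j}[\partial_x^\beta u]_{\alpha+j},\qquad A_j':=\max_{|\beta|=j}[\partial_t\partial_x^\beta u]_{\alpha+j+1}
\]
are finite. If $|\gamma|\ge3$, then $\|\nabla_{t,x}\partial_x^\gamma u(t)\|_{L^2(B_{|t|})}=O(|t|^{2-\alpha-|\gamma|})$ tends to $0$ as $t\to-\infty$. The energy inequality in the cone therefore gives
\[
\|\nabla_{t,x}\partial_x^\gamma u(t)\|_{L^2(B_{|t|})}\le\int_{-\infty}^t\|\partial_x^\gamma(u^p)(t')\|_{L^2(B_{|t'|})}\,dt' .
\]
Take $\gamma=\beta+\gamma'$ with $|\beta|=j\ge3$ and $|\gamma'|\le4$. The integrand is at most $|t'|^{1-\alpha-|\gamma|}[\partial_x^\beta(u^p)]_{\alpha+2+j}$. By the Leibniz rule, with $C$ independent of $j$,
\[
A_{j+1}+A_j'\le C\sum_{j_1+\dots+j_p=j}\frac{j!}{j_1!\cdots j_p!}\,A_{j_1}\cdots A_{j_p}\qquad(j\ge3).
\]
Let $y$ solve $y'=Cy^p$, with $y(0)$ so large that $y^{(j)}(0)\ge A_j$ for $j\le3$. By induction $A_j\le y^{(j)}(0)$ for all $j$, and so $A_j+A_j'\le C_1^{j+1}j!$.

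Thus the Cauchy data at any time $t_0<0$ are analytic near $\overline{B_{|t_0|}}$, with bounds that are uniform after rescaling. The Cauchy--Kovalevskaya theorem gives an analytic solution with these data in $\{0\le t-t_0<\delta|t_0|,\ |x|<(1+\delta)|t_0|\}$, where $\delta$ is independent of $t_0$. It equals $u$ inside $\K$, by uniqueness. These local solutions agree on overlaps by analytic continuation.
\end{proof}

\subsection{Blow-up from a profile}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $u$ and $\kappa$ from Proposition~\ref{prop:main}, and extend $u$ by Lemma~\ref{lem:analytic}. The extension still satisfies \eqref{eq:dss}. Put $\omega:=\pi/\log\kappa$ and $u^*(t,x):=u(t-T,x)$, and define $W$ by \eqref{eq:ustar}. Then \eqref{eq:dss} says that $W(\theta+\pi,y)=-W(\theta,y)$. We have $\max_\K|U|=1$, and $|t|^\alpha\to1$ uniformly for $\kappa^{-1/2}\le|t|\le\kappa^{1/2}$. This gives (ii), and in particular $W\ne0$ for large $p$. Part (i) and the first assertion of (iii) follow.

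For the rest of (iii), multiply $(u^*,\partial_tu^*)(0,x')$ by a function in $C_c^\infty(\{|x|<\rho_*T\})$ which equals $1$ for $|x|\le T$. By the local theory \cite{So}, these data have a maximal smooth solution, whose supremum norm is unbounded if its lifespan $T'$ is finite. By finite speed of propagation, it agrees with $u^*(t,x')$ in the cone for $t<\min\{T,T'\}$. Since $u^*$ is unbounded near the vertex, $T'\le T$.
\end{proof}

\section{The limiting profile}\label{sec:U}

\subsection{An invariant class of functions}
For $x=(z_1,z_2,z_3)\in\C^3$ let $q:=z_1^2+z_2^2+z_3^2$ and $Q:=2|q|^2-|x|^4$. One has $\Delta|q|^2=16|x|^2$ and $|\nabla|q|^2|^2=16|x|^2|q|^2$. Hence $\Delta Q=0$ and $|\nabla Q|^2=16|x|^6$. The restriction $f$ of $Q$ to $\Sp^5$ therefore satisfies
\[
\Delta_{\Sp^5}(\varphi\circ f)=16\big((1-f^2)\varphi''(f)-2f\varphi'(f)\big).
\]
If $P_n$ is the Legendre polynomial, it follows that $P_n(f)$ is a spherical harmonic of degree $4n$. In particular $\int P_n(f)\,de=0$ for $n\ge1$, where $de$ is the normalized surface measure. So $f$ is uniformly distributed on $[-1,1]$.

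Let $e_s:=(\cos s,i\sin s,0)$, so that $f(e_s)=\cos4s$. Multiplication by a phase makes $q\ge0$, and a rotation then brings any unit vector to some $e_s$ with $0\le s\le\frac\pi4$. Thus the level sets of $f$ are the $G$-orbits, and $M_\pm=\{f=\pm1\}$. If $dg$ is the Haar probability measure of $G$, then
\begin{equation}\label{eq:measure}
\int_{\Sp^5}\varphi\,de=\int_0^{\pi/8}\!\!\int_G\big(\varphi(ge_s)+\varphi(ge_{\pi/4-s})\big)\,dg\;2\sin4s\,ds .
\end{equation}
For $e\in\Sp^5$ define $s(e)\in[0,\frac\pi8]$ by $|f(e)|=\cos4s(e)$. Then $\dist(e,M)\le s(e)$, where $M:=M_+\cup M_-$.

Let $\Sym$ be the space of continuous real functions on $\K$ which, for each fixed $t$ and $|x|$, are odd functions of $f(x/|x|)$. Equivalently, their expansions in spherical harmonics contain only the $P_n(f)$ with $n$ odd. Elements of $\Sym$ vanish at $x=0$. The space $\Sym$ is preserved by dilations, by odd powers, and by multiplication by continuous functions of $t$.

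\subsection{The wave $U$}
\begin{lemma}\label{lem:U}
The function $U$ belongs to $\Sym$. All its derivatives are bounded on $\K$, and $|U|\lesssim\jb t^{-3/2}$ there. There is $R_0>0$ such that $|U|\le1$ on $\K$, with equality exactly at the points $(-R_0,R_0e)$, $e\in M_\pm$, where $U=\pm1$. The function $(R,s)\mapsto U(-R,Re_s)$ has a nondegenerate maximum at $(R_0,0)$.
\end{lemma}

\begin{proof}
The derivatives are bounded because $t+x\cdot e\le0$ on $\K$. Since $M_\pm$ are three-dimensional,
\[
\int e^{r(e'\cdot e-1)}\,d\mu_\pm(e)=\int e^{-r|e-e'|^2/2}\,d\mu_\pm(e)\lesssim\jb r^{-3/2}\qquad(e'\in\Sp^5).
\]
Hence $|U|\lesssim e^{t+|x|}\jb x^{-3/2}\lesssim\jb t^{-3/2}$ on $\K$.

For a spherical harmonic $H$ of degree $l$, the Funk--Hecke formula reads $\int e^{re\cdot e'}H(e')\,de'=8r^{-2}I_{l+2}(r)H(e)$, where $I_\nu>0$ is the modified Bessel function. Since $\Phi$ is $G$-invariant and $P_n(\pm1)=(\pm1)^n$, we get
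\begin{equation}\label{eq:Phi}
\Phi(re)=\frac{16}{r^2}\sum_{n\text{ odd}}(2n+1)I_{4n+2}(r)P_n(f(e)).
\end{equation}
So $U\in\Sym$. Recall that $|P_n|\le1$, $P_1(f)=f$ and $P_n'(1)>0$. It follows that $|\Phi(re_s)|<\Phi(re_0)$ for $0<s<\frac\pi4$, and that $\partial_s^2\Phi(re_s)<0$ at $s=0$. Also, $\Phi(re_s)$ is even in $s$, and $|U|$ is strictly increasing in $t$ where it is nonzero. It remains to show that the positive function $h(R):=e^{-R}\Phi(Re_0)$ has a unique maximum on $(0,\infty)$, and that it is nondegenerate.

Under $\mu_+$, the variable $\zeta=e_0\cdot e$ is the product of $\cos\vartheta$ and an independent uniform variable on $[-1,1]$. Its density is even, positive on $(-1,1)$, and strictly decreasing in $|\zeta|$. Under $\mu_-$, the same variable is uniform on $[-2^{-1/2},2^{-1/2}]$. The difference $\sigma$ of the two densities therefore changes sign at most four times, and
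\[
h'(R)=-\int_{-1}^1e^{-R(1-\zeta)}(1-\zeta)\sigma(\zeta)\,d\zeta .
\]
We use Laguerre's rule of signs \cite[Part~V]{PS}: the Laplace transform of a nonzero compactly supported function with at most $n$ sign changes has at most $n$ real zeros, counted with multiplicity. So $h'$ has at most four real zeros. By \eqref{eq:Phi}, it has a triple zero at $R=0$. Hence it has at most one positive zero, which is simple. As $h(0)=h(\infty)=0$, this zero $R_0$ exists and is the required maximum.
\end{proof}

The set $\Gamma:=\{X\in\K:|U(X)|\ge\frac12\}$ is compact and does not meet the axis. Fix $\ell,L_0>0$ such that
\[
\Gamma\subset\{2\ell<|x|\le-t<L_0\}.
\]
Fix also a smooth function $\phi:=\phi_0(|U|)$ on $\K$, with $0\le\phi\le1$, which is supported in $\Gamma$ and equals $1$ where $|U|\ge\frac23$.

\section{The fixed-point problem}\label{sec:fp}

From now on, $C^j$ and $H^j$ denote space-time norms. We use the standard Sobolev, interpolation and Gagliardo--Nirenberg inequalities on fixed Lipschitz domains, including $\K$ itself \cite{AF}.

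\subsection{The retarded solution}
If $F$ is defined on $\K$ and vanishes for large $-t$, let $\Box^{-1}F$ be the solution of $\Box z=F$ which vanishes for large $-t$. It is well defined on $\K$, because $\K$ contains the past of each of its points. The operator $\Box^{-1}$ commutes with derivatives. It also commutes with the projection onto any given spherical harmonic, so it preserves $\Sym$. If $F=0$ for $t\le-2L$, then extending $F$ and applying the energy inequality gives
\begin{equation}\label{eq:energy}
\|\Box^{-1}F\|_{H^{j+1}(\K)}\le C_{j,L}\|F\|_{H^j(\K)} .
\end{equation}
For $F\in C^2$, with $\sigma:=t-t'$, we also have
\begin{equation}\label{eq:kernel}
\Box^{-1}F(t,x)=\frac1{8\pi^3}\iint_{|x-y|<\sigma}\frac{\big(\sigma^{-2}\partial_t^2F+3\sigma^{-3}\partial_tF+3\sigma^{-4}F\big)(t',y)}{\sqrt{\sigma^2-|x-y|^2}}\,dy\,dt' .
\end{equation}
To see this for smooth $F$, let $J(\sigma,t'):=\int_{|x-y|<\sigma}F(t',y)(\sigma^2-|x-y|^2)^{-1/2}dy$. The solution formula in even dimensions \cite[\S2.4]{Ev} and Duhamel's principle give
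\[
8\pi^3\,\Box^{-1}F(t,x)=\int_0^\infty\big(\sigma^{-2}\partial_\sigma^2J-\sigma^{-3}\partial_\sigma J\big)(\sigma,t-\sigma)\,d\sigma .
\]
Write $\partial_\sigma=\frac d{d\sigma}+\partial_{t'}$ along $t'=t-\sigma$, and integrate by parts. There are no boundary terms, since $J=O(\sigma^5)$. This gives \eqref{eq:kernel}, and the case $F\in C^2$ follows by approximation.

\subsection{Setting}\label{sec:setting}
Let $k:=200$. We use three further constants. The first, $\eps\in(0,\frac1{60}]$, is small depending only on $U$. The second, $B\ge\sup_\K\jb t^{3/2}|U|$, is chosen in Section~\ref{sec:end}. The third, $L\ge L_0$, is then chosen so that $4BL^{-3/2}\le\frac1{20}$. Finally $p$ is taken large. Implicit constants never depend on $p$, and they may depend on $B$ and $L$ unless we say otherwise. Put
\[
\Omega:=\K(0,2L),\qquad\Omega_1:=\K(\ell,2L).
\]

Let $\V$ be the set of $v\in\Sym\cap H^{k+1}(\K)$ which vanish for $t\le-4Lp$ and satisfy
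\begin{equation}\label{eq:V}
|v|\le B\jb t^{-3/2}\ \text{ on }\K,\qquad\|v-U\|_{C^3(\Omega)}\le\eps,\qquad\|v\|_{H^{k+1}(\K)}\le p^5 .
\end{equation}
This is a convex compact subset of $C^3(\K(0,4Lp))$. Fix a smooth nondecreasing $\psi$ with $\psi=0$ on $(-\infty,-2]$ and $\psi=1$ on $[-1,\infty)$. Then $\psi(t/2L)U\in\V$ for large $p$, so $\V$ is not empty.

Given $v\in\V$ and $\kappa\in[p/2,2p]$, define
\begin{equation}\label{eq:sum}
v_n(X):=(-1)^n\kappa^{n\alpha}v(\kappa^nX),\qquad u:=\sum_{n\in\Z}v_n,\qquad b:=\sum_{n\le0}v_n .
\end{equation}
The sum over $n>0$ is locally finite on $\K\setminus\{0\}$, and the sum over $n\le0$ converges by the proof of the next lemma. By construction, $u$ satisfies \eqref{eq:dss}. Note that $\kappa^\alpha\to1$ as $p\to\infty$. All the estimates below are uniform in $(v,\kappa)$.

\begin{lemma}\label{lem:u}
Let $N:=p^{5-3/(k+1)}$. For large $p$:
\begin{enumerate}[(a)]
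\item $\|b-v\|_{C^3(\Omega)}\lesssim p^{-1}$, so that $\|b-U\|_{C^3(\Omega)}\le2\eps$. Also $\|b\|_{C^6(\Omega)}\lesssim p^{1/4}$ and $\|b\|_{H^k(\Omega)}\lesssim N$.
\item On $\Omega_1$ we have $u=b+v_1$. Moreover
\[
\|v_1\|_{C^j(\Omega_1)}\lesssim p^{j-5/4}\quad(j\le6),\qquad\|v_1\|_{H^j(\K)}\lesssim p^{j-7/2}N\quad(j\le k).
\]
\item On $\K(L/\kappa,2L)$ we have $u=b+v_1+v_2$ and $|u|\le|U|+\frac1{12}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first bound in \eqref{eq:V} gives $\|v\|_{L^2}\lesssim p^2$. Interpolation with the third gives $\|v\|_{H^k}\lesssim N$, and Sobolev embedding gives $\|v\|_{C^{k-3}}\lesssim p^5$.

(a) Since $v$ vanishes on the axis, $|v|\lesssim|x|$ on $\Omega$. Thus for $n\le-1$ we have $\|v_n\|_{C^3(\Omega)}\lesssim\kappa^n$ and $\|v_n\|_{C^{k-3}(\Omega)}\lesssim\kappa^np^5$. For $4\le j\le k$ we also have $\|\nabla^jv_n\|_{L^2}\lesssim\kappa^{n(j-7/2)}N$. Now sum in $n$. The $C^6$ bound follows by interpolating between $C^0$ and $C^{k-3}$, since $\frac{30}{k-3}<\frac14$.

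(b) The terms with $n\ge2$ vanish on $\Omega_1$ because of the support of $v$. We have $\|v_1\|_{C^0(\Omega_1)}\lesssim p^{-3/2}$ and $\|v_1\|_{C^{k-3}}\lesssim p^{k+2}$. Interpolation gives
\[
\|v_1\|_{C^j(\Omega_1)}\lesssim p^{\,j-\frac32+\frac{13j}{2(k-3)}},
\]
and $\frac{39}{k-3}<\frac14$. The Sobolev bound follows by scaling.

(c) The terms with $n\ge3$ vanish on this set. Each of $|v_1|$ and $|v_2|$ is at most $2BL^{-3/2}$, and $2\eps+\frac1{20}\le\frac1{12}$.
\end{proof}

\subsection{Construction of the map}
Consider the trace $\hat b(R,s):=b(-R,Re_s)$ on the rectangle $[2\ell,L_0]\times[-\frac\pi8,\frac\pi8]$. It is even in $s$, and it is $O(\eps)$-close in $C^3$ to the trace of $U$. By Lemma~\ref{lem:U}, if $\eps$ is small then $|\hat b|$ has a unique maximum. It is nondegenerate, and by evenness it lies at a point $(R_1,0)$. Let
\[
m:=\hat b(R_1,0),\qquad\lambda:=\frac{\partial_tb}{b}(-R_1,R_1e_0),\qquad\nabla^2\log\hat b(R_1,0)=:-\begin{pmatrix}H_1&0\\0&H_2\end{pmatrix}.
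\]
The numbers $R_1-R_0$, $m-1$ and $\lambda-1$ are $O(\|b-U\|_{C^3(\Omega)})$; for $\lambda$ this is because $\partial_tU=U$. The numbers $H_1,H_2$ lie in a fixed compact subset of $(0,\infty)$. Since $b\in\Sym$, there is $c>0$, depending only on $U$, such that
\begin{equation}\label{eq:gauss}
|b(-R,Re)|\le m\exp\big(-c(R-R_1)^2-c\,s(e)^2\big)\qquad(2\ell\le R\le L_0,\ e\in\Sp^5).
\end{equation}

Let $\chi(t):=\psi(t/L)-\psi(\kappa t/L)$. This function is supported in $[-2L,-L/\kappa]$ and equals $1$ on $\Gamma$. Moreover
\begin{equation}\label{eq:partition}
\sum_{n\in\Z}\chi(\kappa^nt)=1\qquad(t<0).
\end{equation}
We define
\[
F:=\chi\,(u/m)^p,\qquad\gamma:=\pi h_0\,R_1^{5/2}\lambda^{3/2}H_1^{-1/2}H_2^{-1},
\]
and then the map $\mathcal T(v,\kappa):=(v',\kappa')$ by
\begin{equation}\label{eq:map}
\kappa':=p\lambda,\qquad v'(X):=\gamma^{-1}(\kappa')^{-\alpha}\,(\Box^{-1}F)(X/\kappa').
\end{equation}
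The number $\gamma$ is bounded above and below by positive constants depending only on $U$.

\begin{lemma}\label{lem:fixed}
If $\mathcal T(v,\kappa)=(v,\kappa)$, then $u\in C^\infty(\K\setminus\{0\})$ and $\Box u+au^p=0$, where $a:=\gamma^{-1}m^{-p}>0$.
\end{lemma}

\begin{proof}
By \eqref{eq:map}, $v_1=-\gamma^{-1}\Box^{-1}F$. That is, $\Box v_1=-a\chi u^p$. Rescaling, and using \eqref{eq:dss}, the identity $p\alpha=\alpha+2$ and the oddness of $p$, we get $\Box v_{n+1}=-a\chi(\kappa^nt)u^p$ for all $n$. The equation follows from \eqref{eq:partition}.

Suppose $v\in H^j(\K)$ with $j\ge k$. As in Lemma~\ref{lem:u}, $b+v_1+v_2\in H^j(\Omega)$, and this space is an algebra. So $F\in H^j(\K)$, and $v\in H^{j+1}(\K)$ by \eqref{eq:energy}. Hence $v$ is smooth, and so is $u$.
\end{proof}

\section{Proof of the bounds}\label{sec:bounds}

We split the source into a contact part and a remainder:
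\[
F=F_0+F_1,\qquad F_0:=\phi\,(u/m)^p,\qquad F_1:=\chi(1-\phi)(u/m)^p .
\]

\subsection{The source}
For $X=(t,Re)\in\K$ put
\[
\xi:=p(t+R)\le0,\qquad E(X):=\mathbf 1_\Gamma(X)\exp\Big(\frac\xi2-cp(R-R_1)^2-cp\,s(e)^2\Big).
\]

\begin{lemma}\label{lem:source}
For large $p$:
\begin{enumerate}[(a)]
\item $|\partial^\beta F_0|\le Cp^{|\beta|}E$ for $|\beta|\le6$, with $C$ independent of $B$ and $L$.
\item Write $R=R_1+p^{-1/2}y_1$ and $s(e)=p^{-1/2}y_2$. As $p\to\infty$, uniformly for bounded $(\xi,y_1,y_2)$,
\[
p^{-2}\partial_t^2F_0=\operatorname{sgn}f(e)\,\lambda^2\exp\big(\lambda\xi-\tfrac12H_1y_1^2-\tfrac12H_2y_2^2\big)+o(1).
\]
\item $\|F_0\|_{H^k(\K)}\lesssim p^{k-5/2}N$ and $\|F_1\|_{H^k(\K)}\lesssim(9/10)^p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) On $\Gamma$ we have $|b|\ge\frac13$ and $\partial_tb/b\ge\frac12$. If $(t,x)\in\Gamma$, the segment from $(t,x)$ to $(-|x|,x)$ lies in $\Gamma$, since $|U|$ increases with $t$. Integrating along this segment and using \eqref{eq:gauss}, we get $|b/m|^p\le E$ on $\Gamma$. By Lemma~\ref{lem:u}(b),
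\begin{equation}\label{eq:ub}
(u/b)^p=1+O(p^{-1/4})\qquad\text{on }\Gamma .
\end{equation}
Lemma~\ref{lem:u} also gives $|\nabla^ju|\le Cp^{j-1}$ on $\Gamma$ for $1\le j\le6$. Here $C$ depends only on $U$ once $p$ is large, because the bounds with constants depending on $B$ and $L$ have a spare power of $p$. The chain rule now gives (a).

(b) At the points in question $\phi=1$, and
\[
p^{-2}\partial_t^2F_0=\Big(\frac um\Big)^p\Big(\frac{p-1}p\Big(\frac{\partial_tu}u\Big)^2+\frac{\partial_t^2u}{pu}\Big).
\]
The bracket equals $\lambda^2+o(1)$ by Lemma~\ref{lem:u}. For the first factor, use \eqref{eq:ub} and Taylor's formula for $\log|b|$. The remainders are uniform because $b$ is bounded in $C^3$.

(c) On $\Gamma$, the function $|u/m|^p$ is bounded. So a derivative of $F_0$ of order at most $k$ is bounded by a sum of terms $Cp^j\prod_{i=1}^j|\partial^{\beta_i}u|$, with $0\le j\le k$, $|\beta_i|\ge1$ and $\sum|\beta_i|\le k$. Since $\|\nabla u\|_{L^\infty(\Omega_1)}\lesssim1$, the Gagliardo--Nirenberg inequality applied to $\nabla u$ gives
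\[
\|F_0\|_{H^k}\lesssim1+\sum_{j=1}^kp^j\|u\|_{H^{k+1-j}(\Omega_1)} .
\]
By Lemma~\ref{lem:u}, $v_1$ contributes $O(p^{k-5/2}N)$ to each term. The function $b$ contributes $O(p^{k-3}N)$ if $j\le k-3$. It contributes $O(p^k)$ if $j\ge k-2$, by its $C^3$ bound. This proves the first estimate.

On the support of $F_1$ we have $|U|\le\frac23$. By Lemma~\ref{lem:u}(c), $u=b+v_1+v_2$ and $|u/m|\le\frac45$ there. The norms $\|b+v_1+v_2\|_{H^k(\Omega)}$ and $\|\chi\|_{C^k}$ are bounded by a fixed power of $p$. Every term in a derivative of $F_1$ of order at most $k$ contains the factor $(u/m)^{p-k}$. Hence $\|F_1\|_{H^k}\lesssim p^C(4/5)^{p-k}$, with $C$ depending only on $k$.
\end{proof}

\subsection{A pointwise bound for the emitted wave}
Let $X=(t,x)\in\K$ and $r:=|x|$. For a point $(t',y)$ in the past of $X$, write
\[
y=Re,\qquad D:=|x-y|,\qquad\eta:=t-t'-D\ge0 .
\]
The following identity localizes the integral \eqref{eq:kernel}:
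\begin{equation}\label{eq:causal}
t'+R=(t+r)-\eta-(D+r-R).
\end{equation}
Each of the three terms on the right makes a nonpositive contribution.

\begin{lemma}\label{lem:pointwise}
If $g\in C^2(\K)$ and $|\partial_t^jg|\le p^jE$ for $j\le2$, then
\[
|\Box^{-1}g(X)|\le C(1+p|t|)^{-3/2}\qquad\text{on }\K,
\]
with $C$ independent of $B$ and $L$.
\end{lemma}

\begin{proof}
All constants in this proof depend only on $U$. We may assume $|t|\le L_0$, since otherwise the left side vanishes. In \eqref{eq:kernel} we have $\sigma\ge D$ and $\sigma^2-D^2\ge2D\eta$. Using \eqref{eq:causal} and integrating in $\eta$, we get
\begin{equation}\label{eq:red}
|\Box^{-1}g(X)|\lesssim e^{p(t+r)/2}\int_{2\ell}^{L_0}e^{-cp(R-R_1)^2}I(R)\,dR,
\end{equation}
where
\[
I(R):=\int_{\Sp^5}K(D)\,e^{-p(D+r-R)/2}\,e^{-cp\dist(e,M)^2}\,de,\qquad K(D):=p^{3/2}D^{-5/2}+p^{-1/2}D^{-9/2}.
\]
We claim that
\begin{equation}\label{eq:I}
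I(R)\lesssim p^{1/2}(1+pr)^{-3/2}.
\end{equation}
Given this, \eqref{eq:red} is $O(e^{p(t+r)/2}(1+pr)^{-3/2})$. The lemma follows, because $|t|=r+|t+r|$.

To prove \eqref{eq:I}, write $x=re'$, $\vartheta:=|e-e'|$ and $\delta:=|R-r|$. Then $D^2=\delta^2+rR\vartheta^2$, and so
\[
D+r-R\ge D-\delta\ge\frac{rR\vartheta^2}{2D}.
\]

Suppose first that $r\le\ell$. Then $D$ is comparable to $1$, and $K(D)\lesssim p^{3/2}$. Since $M$ is a compact three-dimensional submanifold of $\Sp^5$, the set $\{\dist(e,M)\le\delta_1,\ \vartheta\le\delta_2\}$ has measure $O(\delta_1^2\delta_2^3)$. Hence, for some $c'>0$,
\[
I(R)\lesssim p^{3/2}\int e^{-c'pr\vartheta^2-cp\dist(e,M)^2}\,de\lesssim p^{3/2}\,p^{-1}(1+pr)^{-3/2}.
\]

Suppose now that $r\ge\ell$. Then $D$ is comparable to $\delta+\vartheta$, and
\[
I(R)\lesssim\int_0^2K(\delta+\vartheta)\,e^{-c'p\vartheta^2/(\delta+\vartheta)}\,\vartheta^4\,d\vartheta .
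\]
The range $\vartheta\ge\delta$ contributes at most
\[
C\int_0^\infty\big(p^{3/2}\vartheta^{3/2}+p^{-1/2}\vartheta^{-1/2}\big)e^{-c'p\vartheta/2}\,d\vartheta\lesssim p^{-1}.
\]
The range $\vartheta\le\delta$ contributes at most
\[
CK(\delta)\min\{\delta^5,(\delta/p)^{5/2}\}\lesssim p^{-1}+\min\{p^{-1/2}\delta^{1/2},\,p^{-3}\delta^{-2}\}\lesssim p^{-1}.
\]
This is \eqref{eq:I} for $r\ge\ell$.
\end{proof}

\subsection{The emitted wave at the focus}
\begin{lemma}\label{lem:focus}
As $p\to\infty$, $(\Box^{-1}F_0)(Z/\kappa')=\gamma U(Z)+o(1)$, uniformly for $Z$ in compact subsets of $\K$ and for $(v,\kappa)\in\V\times[p/2,2p]$.
\end{lemma}

\begin{proof}
Let $Z=(\tau,z)$, and use \eqref{eq:kernel} at $X=Z/\kappa'$. Parametrize $e$ as in \eqref{eq:measure}, and set
\[
\eta=\frac{\eta'}p,\qquad R=R_1+\frac{y_1}{\sqrt p},\qquad s=\frac{y_2}{\sqrt p}.
\]
The area of $\Sp^5$ is $\pi^3$. So, for bounded $(\eta',y_1,y_2)$, on each of the two halves of the sphere,
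\[
dy\,dt'=\big(8\pi^3R_1^5y_2+o(1)\big)\,p^{-5/2}\,d\eta'\,dy_1\,dy_2\,dg .
\]
Also $D=R-z\cdot e/\kappa'+O(p^{-2})$ and $\kappa'=p\lambda$. Therefore $\xi=p(t'+R)$ satisfies
\[
\lambda\xi=\tau+z\cdot e-\lambda\eta'+O(p^{-1}),
\]
while
\[
\sigma=R_1+o(1),\qquad(\sigma^2-D^2)^{-1/2}=p^{1/2}(2R_1\eta')^{-1/2}(1+o(1)).
\]

By Lemma~\ref{lem:source}(a) and \eqref{eq:causal}, the integrand in the new variables is dominated by
\[
C(\eta')^{-1/2}e^{-\eta'/2}\,y_2\,e^{-c(y_1^2+y_2^2)} .
\]
The terms of \eqref{eq:kernel} containing $F_0$ and $\partial_tF_0$ carry an extra factor $O(p^{-1})$. For the term containing $\partial_t^2F_0$ we use Lemma~\ref{lem:source}(b). On the two halves of the sphere, $e$ tends to $ge_0\in M_+$ and to $ge_{\pi/4}\in M_-$, and the signs are opposite. Up to $o(1)$, the integral is thus
\[
\frac{R_1^3\lambda^2}{\sqrt{2R_1}}\int_0^\infty\frac{e^{-\lambda\eta'}}{\sqrt{\eta'}}\,d\eta'\int_\R e^{-H_1y_1^2/2}\,dy_1\int_0^\infty y_2e^{-H_2y_2^2/2}\,dy_2\int e^{\tau+z\cdot e}\,d(\mu_+-\mu_-)(e).
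\]
This equals $\pi R_1^{5/2}\lambda^{3/2}H_1^{-1/2}H_2^{-1}e^\tau\Phi(z)=\gamma U(Z)$. Both the domination and the convergence on bounded sets are uniform, so the error is uniform.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}\label{sec:end}
We first check that $\mathcal T$ maps $\V\times[p/2,2p]$ into itself. Since $\lambda=1+O(\eps)$, we have $\kappa'\in[p/2,2p]$. The function $v'$ belongs to $\Sym$, and it vanishes for $t\le-2L\kappa'$, hence for $t\le-4Lp$. By \eqref{eq:energy} and Lemma~\ref{lem:source}(c), the contribution of $F_1$ to $v'$ is exponentially small in $C^4$. It remains to verify the three bounds in \eqref{eq:V}.

\emph{Decay.} By Lemmas~\ref{lem:source}(a) and~\ref{lem:pointwise}, the contribution of $F_0$ to $|v'|$ is at most $B_0\jb t^{-3/2}$, where $B_0$ does not depend on $B$ or $L$. We now fix
\[
B:=\max\big\{2B_0,\ \sup\nolimits_\K\jb t^{3/2}|U|\big\},
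\]
and then $L$ as in Section~\ref{sec:setting}. The contribution of $F_1$ is exponentially small and supported in $|t|\le4Lp$. So $|v'|\le B\jb t^{-3/2}$ for large $p$.

\emph{Closeness to $U$.} Apply Lemma~\ref{lem:pointwise} to a constant multiple of $p^{-|\beta|}\partial^\beta F_0$, for $|\beta|\le4$. This gives $\|v'\|_{C^4(\K)}\lesssim1$. By Lemma~\ref{lem:focus}, $v'-U\to0$ uniformly on compact sets. Interpolation, and the decay of $v'$ and $U$, then give
\begin{equation}\label{eq:close}
\|v'-U\|_{C^3(\Omega)}+\|v'-U\|_{L^\infty(\K)}=o(1).
\end{equation}

\emph{The high norm.} By scaling, \eqref{eq:energy} and Lemma~\ref{lem:source}(c),
\[
\|\nabla^{k+1}v'\|_{L^2(\K)}\lesssim p^{\frac72-(k+1)}\|F\|_{H^k(\K)}\lesssim N .
\]
The decay bound gives $\|v'\|_{L^2}\lesssim p^2$. Hence $\|v'\|_{H^{k+1}}\lesssim N=o(p^5)$, and $v'\in\V$ for large $p$.

Next, for fixed $p$, the map $\mathcal T$ is continuous. Indeed, $b\in C^3(\Omega)$ depends continuously on $(v,\kappa)$, and therefore so do $R_1$, $m$, $\lambda$, $H_1$ and $H_2$. So $F$ is continuous with values in $L^2$, and by \eqref{eq:energy} the same holds for $v'$. On the compact set $\V$, the $L^2$ and $C^3$ topologies coincide.

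Schauder's theorem now gives a fixed point $(v,\kappa)$. By Lemma~\ref{lem:fixed}, the function $a^{1/(p-1)}u$ is a smooth real solution of \eqref{eq:nlw} on $\K\setminus\{0\}$, and it satisfies \eqref{eq:dss}.

Finally, let $p\to\infty$. By \eqref{eq:close} and Lemma~\ref{lem:u}(a), $\|b-U\|_{C^3(\Omega)}\to0$. Thus $m\to1$ and $\kappa/p=\lambda\to1$. Consequently $a^{1/(p-1)}=\gamma^{-1/(p-1)}m^{-p/(p-1)}\to1$. On $\K(\kappa^{-1/2},\kappa^{1/2})$ we have
\[
|v_n|\lesssim\kappa^{n+1/2}\quad(n\le-1),\qquad|v_n|\lesssim\kappa^{n\alpha-\frac32(n-\frac12)}\quad(n\ge1).
\]
So $u-v\to0$ uniformly on this set, and \eqref{eq:close} gives the last assertion of the proposition. \qed

\appendix
\section{Continuously self-similar profiles}\label{app}

Applying the maximum principle to $\partial_tu$, rather than to $u$, gains one unit in the range of $s_c$. No symmetry is assumed.

\begin{proposition}
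Let $d\ge2$, let $p\ge3$ be odd, and assume $s_c\le\frac52$. If $W\in C^3(\overline{B_1})$ is real and $u=(-t)^{-\alpha}W(x/(-t))$ solves \eqref{eq:nlw} for $|x|<-t$, then $W=0$.
\end{proposition}

\begin{proof}
Write $\partial_tu=(-t)^{-\alpha-1}Z(x/(-t))$, with $Z\in C^2(\overline{B_1})$. Differentiating \eqref{eq:nlw} in $t$ gives, on the closed ball,
\[
(\delta_{ij}-y_iy_j)\partial_i\partial_jZ-2(\alpha+2)\,y\cdot\nabla Z=\big((\alpha+1)(\alpha+2)+pW^{p-1}\big)Z .
\]
Suppose that $Z$ has a positive maximum. The right side is positive at that point. If the point is interior, the left side is nonpositive. If it lies on the boundary, the left side equals
\[
\Delta_{\Sp^{d-1}}Z+(2s_c-5)\,\partial_rZ .
\]
This is again nonpositive, because $\Delta_{\Sp^{d-1}}Z\le0$ and $\partial_rZ\ge0$ there. Hence $Z\le0$, and in the same way $Z\ge0$. So $u$ is independent of $t$. Letting $t\to-\infty$ with $x$ fixed shows that $u=0$.
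\end{proof}

\end{document}
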